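\documentclass[11pt, reqno]{amsart}
\usepackage[margin=2.75cm]{geometry}
\usepackage{amsmath, amssymb, amsthm, esint}
\usepackage[colorlinks=true, urlcolor=blue, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Sp}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}

\begin{document}

\title[Sharp volume bound for large scalar curvature]{The sharp volume bound under a Ricci lower bound and large scalar curvature}
\author{Claude}
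\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C20; Secondary 53C21, 53C23, 53C24.}
\keywords{volume comparison, Ricci curvature, scalar curvature, collapsing, football theorem}

\begin{abstract}
Let $n\ge5$. We prove that if $\varepsilon$ is sufficiently large, depending only on $n$, then every closed Riemannian manifold $(N^n,g)$ with $\Ric_g\ge(n-1)g$ and $R_g\ge n(n-1)(1+\varepsilon)$ satisfies
$$|N|_g\le\frac{4}{2+n\varepsilon}\left(\frac{n-3}{n-1}\right)^{\frac{n-2}{2}}|\Sp^n|.$$
The bound is attained by a product of round spheres $\Sp^{n-2}\times\Sp^2$, and by no other manifold. In this range it replaces Kwong's factor $(1+n\varepsilon)^{-1/2}$ by the optimal one. The proof combines a sharp Bishop inequality for collapsed limit spaces with the Gauss--Bonnet theorem on the fibres of a map built from eigenfunctions.
\end{abstract}
\maketitle

\section{Introduction}

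Write $\Sp^n(a)$ for the round sphere of radius $a$, and $\Sp^n=\Sp^n(1)$. By Bishop's theorem, $\Sp^n$ has the largest volume among closed connected $n$-manifolds with $\Ric_g\ge(n-1)g$. We study how the largest volume changes when the scalar curvature is required to exceed that of $\Sp^n$. For $\varepsilon\ge0$, let $V_n(\varepsilon)$ be the supremum of $|N|_g/|\Sp^n|$ over closed connected manifolds $(N^n,g)$ with
\begin{equation}\label{eq:hyp}
\Ric_g\ge(n-1)g,\qquad R_g\ge n(n-1)(1+\varepsilon).
\end{equation}

Bray's football theorem \cite{Bray} determines $V_3$. Bray conjectured that in every dimension $V_n(\varepsilon)=(1+\varepsilon)^{-n/2}$ for small $\varepsilon$. This was proved by Jiang, Li, and Wang \cite{JLW}; for the equality case see also \cite{FY}. For arbitrary $\varepsilon$, Kwong \cite{Kwong} proved
\begin{equation}\label{eq:kwong}
V_n(\varepsilon)\le(1+n\varepsilon)^{-1/2}.
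\end{equation}

The order of $V_n$ for large $\varepsilon$ follows from the solution of Gromov's volume growth conjecture by Ge \cite{Ge}, Kong and Zhu \cite{KZ}, and Antonelli \cite{Ant}. We use it in the form of \cite[Corollary~2.3]{HHL}: on a complete $n$-manifold,
\begin{equation}\label{eq:gromov}
\Ric\ge0,\quad R\ge\sigma>0\qquad\Longrightarrow\qquad |B_r(p)|\le C(n)\sigma^{-1}r^{n-2}.
\end{equation}
Thus $V_n(\varepsilon)\le C(n)/(1+\varepsilon)$. Li and Li \cite{LL} found the best constant in \eqref{eq:gromov} in the limit $r\to\infty$ on a noncompact manifold. To our knowledge, for $n\ge4$ neither the value of $V_n(\varepsilon)$ for any large $\varepsilon$ nor the limit of $\varepsilon V_n(\varepsilon)$ was known. Our main result determines $V_n$ on a half-line, together with its maximizers.

\begin{theorem}\label{thm:main}
For each $n\ge5$ there is $\varepsilon_n<\infty$ with the following property. If $\varepsilon\ge\varepsilon_n$ and $(N^n,g)$ is a closed connected manifold satisfying \eqref{eq:hyp}, then
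\begin{equation}\label{eq:main}
\frac{|N|_g}{|\Sp^n|}\le\frac{4}{2+n\varepsilon}\left(\frac{n-3}{n-1}\right)^{\frac{n-2}{2}}.
\end{equation}
Equality holds if and only if $(N,g)$ is isometric to $\Sp^{n-2}(a)\times\Sp^2(b)$, where
$$a^2=\frac{n-3}{n-1},\qquad b^2=\frac{2}{(n-1)(2+n\varepsilon)}.$$
\end{theorem}

No upper curvature bound, symmetry, or topological condition is assumed.

\begin{remark}
It is natural to ask whether, for all $n\ge4$ and $\varepsilon\ge0$, the number $V_n(\varepsilon)$ is the larger of $(1+\varepsilon)^{-n/2}$ and the right side of \eqref{eq:main}. We do not settle the intermediate range, and our $\varepsilon_n$ comes from a compactness argument. The case $n=4$ also remains open. The assumption $n\ge5$ enters only through Proposition~\ref{prop:ray}.
\end{remark}

As $\varepsilon\to\infty$, the competing manifolds collapse to a space of dimension $m=n-2$. This space carries a weight, namely the normalized area of the collapsed fibres. The scalar curvature bound forces the weight to be at most one, but the Ricci bound survives only in the weighted sense. We therefore need the following extension of Bishop's theorem. Let $b_m$ be the volume of the unit ball of $\R^m$.

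\begin{theorem}\label{thm:bishop}
Let $m\ge3$, and let $(X,d,\mm)$ be an $\RCD(m-1,m+2)$ space of essential dimension $m$. Suppose that $\mm(B_r(x))\le Cr^m$ for all $x$ and $r$, and that
$$w(x):=\lim_{r\to0}\frac{\mm(B_r(x))}{b_mr^m}\le1\qquad\text{for $\mm$-almost every }x.$$
Then $\mm(X)\le|\Sp^m|$. Equality holds if and only if $X$ is $\Sp^m$ with its volume measure.
\end{theorem}

The proof has three ingredients. The first is an inequality along a single geodesic, whose kernel is unchanged when the geodesic is reversed. Averaging over both endpoints gives Theorem~\ref{thm:bishop}. This symmetry plays the part of Liouville's theorem in \cite{Kwong}, which suggested the argument. We also use the change of parameter of Wylie and Yeroshkin \cite{WY}.

The second is a blow-up at the scale of the fibres, which gives $w\le1$. The same mechanism underlies the sharp constant in \cite{LL}. With Theorem~\ref{thm:bishop}, it shows that a competitor is close to a round $\Sp^{n-2}$, and gives \eqref{eq:main} up to a factor $1+o(1)$.

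The third removes this factor. The first $n-1$ nonconstant eigenfunctions define a map $N\to\Sp^{n-2}$, and we apply the Gauss--Bonnet theorem to its fibres. This follows the level set method of Stern \cite{Stern}; see \cite{Hirsch,HHL} for related arguments in higher dimensions. The errors turn out to be smaller than the gain in Bochner's formula, unless $N$ is a product.

Section~\ref{sec:ray} contains the comparison along a geodesic, and Section~\ref{sec:bishop} proves Theorem~\ref{thm:bishop}. Section~\ref{sec:limit} identifies the collapsed limit, and Section~\ref{sec:main} proves Theorem~\ref{thm:main}. Throughout, $m=n-2$ and $k=m-1$.

\section{A scalar comparison for a weighted Riccati inequality}\label{sec:ray}

Let $k\ge2$ be an integer and $c_k=\int_0^\pi\sin^kt\,dt$. Put $q=2$ if $k=2$, and $q=\frac{17}{10}$ if $k\ge3$, so that $q\ge1+\frac2k$. Define $t_q\in(0,\frac\pi2]$ and a probability density $\kappa$ by
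$$\sin^2t_q=\frac q2,\qquad\kappa(t)=\frac2q\sin2t\;\mathbf 1_{[0,t_q]}(t).$$
Let $0<T<\infty$, let $\phi\ge0$ belong to $H^1[0,t]$ for every $t<T$, and put $w=e^{-\phi}$. For $t\le\frac\pi2$ and $t<T$, set
\begin{equation}\label{eq:Ahat}
\widehat A(t)=\sin^kt\,\exp\left(-\frac1{\sin t}\int_0^t\Big[2\cos(2\tau-t)\,\phi+\tfrac12\sin\tau\sin(t-\tau)\,\phi'^2\Big]d\tau\right).
\end{equation}
This number is unchanged if $\phi(\tau)$ is replaced by $\phi(t-\tau)$. Moreover $\widehat A(t)\le\sin^kt$, and $\widehat A(t)\sim w(0)^2t^k$ as $t\to0$.

\begin{proposition}\label{prop:ray}
Let $A>0$ be log-concave on $(0,T)$. Suppose that $H=A'/A$ satisfies $H\le C/t$ and, in the sense of distributions,
\begin{equation}\label{eq:riccati}
H'+\frac{(H+\phi')^2}{k}+\frac{\phi'^2}{2}+k\le0.
\end{equation}
Then $A/\widehat A$ is nonincreasing, and
\begin{equation}\label{eq:ray}
\int_0^Tw^{2/k}A\,dt\le c_kI,\qquad I:=\int_0^T\kappa\,w^q\,\frac{A}{\widehat A}\,dt.
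\end{equation}
Equality implies $w\equiv1$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Put $D=H-k\cot t$. Since $(H+\phi')^2/k\ge k\cot^2t+2(D+\phi')\cot t$, we have
$$(D\sin^2t)'\le-\phi'\sin2t-\tfrac12\phi'^2\sin^2t.$$
Integration from $0$ gives
\begin{equation}\label{eq:H}
H(t)\le k\cot t-\frac1{\sin^2t}\int_0^t\big(\phi'\sin2\tau+\tfrac12\phi'^2\sin^2\tau\big)d\tau=(\log\widehat A)'(t).
\end{equation}
Thus $A/\widehat A$ is nonincreasing. We may assume $I<\infty$, which forces $A(0+)=0$. Extend $A$ continuously to $[0,T]$ and normalize its maximum to be $A(t_*)=1$.

\emph{Step 2.} Put $z=w^{2/k}$, $y=A^{1/k}$ and $ds=z\,dt$. By \eqref{eq:riccati}, $(y'/z)'\le-y/z$. Hence
\begin{equation}\label{eq:sturm}
y_{ss}\le-z^{-2}y\le-y.
\end{equation}
Sturm comparison gives $y\le\cos(s-s(t_*))$. Therefore $\int zA\,dt=\int y^kds\le c_k$, and equality forces $z\equiv1$. The proposition follows whenever $I\ge1$.

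\emph{Step 3.} By Jensen's inequality and Step 1, $I\ge1$ holds if, for some $t\ge t_q$,
\begin{equation}\label{eq:suff}
1\le\frac{A(t)}{\widehat A(t)}\exp\left(-2\int_0^{t_q}\phi\sin2\tau\,d\tau\right).
\end{equation}
Suppose $t_*>\frac\pi2$. From $H'\le-k$, \eqref{eq:H} and the Cauchy--Schwarz inequality,
$$-\log A(\tfrac\pi2)\le\frac1{2k}\left(\int_0^{\pi/2}\phi'\sin2\tau\,d\tau\right)^2\le\frac14\int_0^{\pi/2}\phi'^2\sin2\tau\,d\tau.$$
This gives \eqref{eq:suff} with $t=\frac\pi2$.

Now let $t\le\frac\pi2$ and $G(\tau)=\sin\tau\sin(t-\tau)/\sin t$. We have
$$\frac{\cos(2\tau-t)}{\sin t}=\frac{\sin2\tau}{\sin^2t}+G'(\tau)\cot t,\qquad\int_0^tG=\frac{1-t\cot t}{2}.$$
Integrate by parts in \eqref{eq:Ahat} and use $2\phi'\cot t-\frac12\phi'^2\le2\cot^2t$. With $\gamma(t)=(1-t\cot t)\cot^2t$, this and Jensen's inequality give
\begin{equation}\label{eq:gamma}
\widehat A(t)\le e^{\gamma(t)}\sin^kt\,\exp\left(-2\int_0^t\frac{\sin2\tau}{\sin^2t}\phi\,d\tau\right)\le e^{\gamma(t)}\sin^{k-2}t\int_0^tw^2\sin2\tau\,d\tau.
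\end{equation}
By concavity in $x^2$, we have $1-t\cot t=\int_0^1\frac{x^2\,dx}{x^2+\cot^2t}\le(1+3\cot^2t)^{-1}$. Hence
\begin{equation}\label{eq:gamma2}
\gamma(t)\le\frac{\cos^2t}{1+2\cos^2t}\le\cos^2t.
\end{equation}
We apply \eqref{eq:gamma} at $t_*$, as a limit if $t_*=T$. If $t_q\le t_*\le\frac\pi2$, its first inequality gives \eqref{eq:suff}, because $e^{\cos^2t}\sin^2t\le1$. If $t_*<t_q$ and $k\ge3$, its second inequality gives $I\ge1$, because $e^{\cos^2t}\sin t\le\sqrt{e/2}<2/q$.

\emph{Step 4.} It remains to treat $k=2$ and $t_*=\frac\pi2-b$ with $b>0$. Here $z=w$ and $c_2=\frac\pi2$. Extend $A$ by zero beyond $T$, and split $I=I_1+I_2$ at $t_*$. By \eqref{eq:gamma} and \eqref{eq:gamma2},
\begin{equation}\label{eq:I1}
1-I_1\le1-e^{-\gamma(t_*)}\le\frac{2\gamma(t_*)}{2+\gamma(t_*)}\le\frac{2}{5+2\csc^2b}.
\end{equation}
For $\sigma>0$ we have $H(t_*+\sigma)\le-2\sigma$ and $A(t_*+\sigma)\le e^{-\sigma^2}$. So \eqref{eq:sturm} gives
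$$\int_0^{t_*}wA\le\frac\pi4-\int_0^b\sin^2\sigma\,d\sigma,\qquad
\int_{\pi/2}^\infty wA\le U(b):=\frac{e^{-b^2}}2\big[(1+b^2)\operatorname{arccot}b-b\big].$$
The second bound uses comparison with $e^{-b^2/2}(\cos s-b\sin s)$. Note that $U(0)=\frac\pi4$ and
$$U'(b)+e^{-b^2}=b^2e^{-b^2}(1-b\operatorname{arccot}b)\le\sin^2b.$$
At $t=t_*+\sigma\le\frac\pi2$ we have $\frac\pi2\kappa/\widehat A\ge\pi\cot t\ge\pi(b-\sigma)$. Also $\max_{0\le w\le1}(w-aw^2)=1-f(a)$, where $f(a)=a$ for $a\le\frac12$ and $f(a)=1-\frac1{4a}$ otherwise. Adding the three intervals yields
$$\int_0^TwA-\frac\pi2I_2\le\frac\pi2-\Gamma(b),\qquad\Gamma(b):=\int_0^be^{-\sigma^2}f(\pi(b-\sigma))\,d\sigma.$$
By \eqref{eq:I1}, strict inequality in \eqref{eq:ray} follows from
\begin{equation}\label{eq:num}
\Gamma(b)>\frac{\pi}{5+2\csc^2b}\qquad(0<b\le\tfrac\pi2).
\end{equation}
Both sides increase with $b$, and Chebyshev's integral inequality gives $\Gamma(b)\ge\frac1\pi(1-\frac{b^2}3)\int_0^{\pi b}f$. Since $8a^3-22a^2+20a-5>0$ for $a\ge\frac12$, we have $f(a)\ge a/(1+\frac25a^2)\ge a/(1+\frac15a^2)^2$. For $b\le0.7$ it follows that
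$$\Gamma(b)\ge\frac{\pi b^2(1-b^2/3)}{2+4b^2}>\frac{\pi b^2}{2+17b^2/3}\ge\frac{\pi}{5+2\csc^2b}.$$
Finally, $\int_0^af=a-\frac38-\frac14\log2a$ for $a\ge\frac12$. This gives $\Gamma(0.7)>0.386$ and $\Gamma(0.9)>0.46$. The right side of \eqref{eq:num} is less than $0.381$ at $0.9$, and less than $0.45$ at $\frac\pi2$. This proves \eqref{eq:num}.
\end{proof}

\section{Volume comparison for collapsed spaces}\label{sec:bishop}

Let $X$ be as in Theorem~\ref{thm:bishop}. It is compact, and the limit $w$ exists and is positive almost everywhere \cite{AHT,BS}. Put $\phi=-\log w\ge0$. We use the calculus of \cite{Gigli}. A test function is a Lipschitz function $u$ with $\Delta u\in H^1\cap L^\infty$. For such $u$, let $Z_u=\tr\nabla^2u-\Delta u$. Han's Bochner inequality \cite{Han} reads
\begin{equation}\label{eq:han}
\mathbf\Gamma_2(u)\ge\big(|\nabla^2u|^2+\tfrac12Z_u^2+k|\nabla u|^2\big)\mm.
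\end{equation}
On a smooth weighted manifold, $Z_u=\langle\nabla\phi,\nabla u\rangle$ and \eqref{eq:riccati} is the usual Riccati inequality. The next two lemmas justify these facts on $X$. An identity of the following kind appears in \cite{Ren}; we prove the form we need.

\begin{lemma}\label{lem:density}
We have $\phi\in L^1(\mm)$, and $\int\phi\dv(\sigma\nabla u)\,d\mm=-\int\sigma Z_u\,d\mm$ for test functions $u,\sigma$.
\end{lemma}

\begin{proof}
Let $p_t$ be the heat kernel and $S(t)=\iint p_t\log p_t$. Apply the inequality $2t|\nabla P_tf|^2\le P_tf^2$, by duality, in each of the $m$ directions of a measurable orthonormal frame. This gives
$$-S'(t)=\iint\frac{|\nabla_xp_t|^2}{p_t}\le\frac m{2t}\,\mm(X).$$
The Gaussian bounds \cite{JLZ} give $S(r^2)\ge-\int\log\mm(B_r(x))\,d\mm-C$. Thus $\int\log(r^m/\mm(B_r(x)))\,d\mm\le C$ for $r\le1$. The integrand is bounded below, so Fatou's lemma gives $\phi\in L^1$.

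For almost every pair $(x,y)$ there is a unique geodesic $\gamma\colon[0,1]\to X$ from $x$ to $y$. Put
$$Q_u(x,y)=\langle\nabla u,\nabla d_y^2\rangle(x)+\langle\nabla u,\nabla d_x^2\rangle(y)=2(u\circ\gamma)'(1)-2(u\circ\gamma)'(0).$$
The second order differentiation formula \cite{GT}, applied to the contractions of $\mm$ towards each endpoint, gives $|Q_u|\le2d(x,y)^2\int_0^1|\nabla^2u|(\gamma_t)\,dt$ almost everywhere. Let $\eta_r=(1-d^2/r^2)_+$ and $\mm_r(x)=\int\eta_r(x,y)\,d\mm(y)$. Integration by parts in $y$ gives
$$\langle\nabla u,\nabla\log\mm_r\rangle=\frac1{\mm_r}\int\eta_r\Delta u\,d\mm(y)-T_ru,\qquad T_ru(x)=\frac1{r^2\mm_r(x)}\int_{B_r(x)}Q_u\,d\mm(y).$$
By the segment inequality, $\limsup_{r\to0}\int_K|T_ru|^2\le C\int_K|\nabla^2u|^2$ for compact $K$. Let $Tu$ be the weak $L^2$ limit along a fixed ultrafilter as $r\to0$. Then $|Tu|\le C|\nabla^2u|$, and $\Delta-T$ is a derivation, being a limit of derivations. Since $u\mapsto Z_u$ is also a derivation, so is $D=T-\tr\nabla^2$, and $|Du|\le C|\nabla^2u|$.

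Apply this bound to $u-\frac12\sum_l\pm(v_l-c_l)^2$, where the $v_l$ are test functions and the rational constants $c_l$ tend to $v_l(x)$. We obtain $|Du|\le C|\nabla^2u-\sum_l\pm dv_l\otimes dv_l|$ almost everywhere. Countably many such sums are dense among the symmetric tensors at almost every point. Hence $D=0$.

Thus $\phi_r=-\log\big((m+2)\mm_r/(2b_mr^m)\big)$ tends to $\phi$ almost everywhere, and $\langle\nabla u,\nabla\phi_r\rangle\rightharpoonup Z_u$. For $\beta\in C_c^\infty(\R)$ it follows that $\int\beta(\phi)\dv(\sigma\nabla u)=-\int\beta'(\phi)\sigma Z_u$. Let $\beta$ tend to the identity with $\beta'$ bounded.
\end{proof}

For $p\in X$, disintegrate $\mm=\int A_\theta(t)\,dt\,d\mathfrak q_p(\theta)$ along the maximal minimizing geodesics $\gamma_\theta$ from $p$, where $t=d(p,\cdot)$. Almost every $A_\theta$ is a $\mathrm{CD}(k,m+2)$ density \cite{CM}. In particular it is log-concave and $A_\theta'/A_\theta\le(m+1)/t$.

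\begin{lemma}\label{lem:needle}
For almost every $p$ and $\mathfrak q_p$-almost every $\theta$, the functions $A_\theta$ and $\phi\circ\gamma_\theta$ satisfy the hypotheses of Proposition~\ref{prop:ray}. The continuous representative of $\phi\circ\gamma_\theta$ has initial value $\phi(p)$.
\end{lemma}

\begin{proof}
Let $\mu_t$ be a Wasserstein geodesic of speed $v$ with bounded densities. Let $e(t)$ be its entropy, which is convex, and let $\varphi(t)=\int\phi\,d\mu_t$. We claim that $\varphi\in H^1_{\rm loc}$ in the interior, and that
\begin{equation}\label{eq:entropy}
e''\ge\mathcal F(e',\varphi'):=\tfrac1m(\varphi'-e')^2+\tfrac12\varphi'^2+kv^2.
\end{equation}
We use the entropic interpolations $\sigma_t^\eta\mm$ with the same endpoints. By \cite{GT}, their densities are uniformly bounded and converge weakly to those of $\mu_t$ as $\eta\to0$. At interior times they solve $\partial_t\sigma+\dv(\sigma\nabla\vartheta)=0$ with test functions $\sigma,\vartheta$, and their entropies satisfy
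$$e_\eta'=-\int\sigma\Delta\vartheta\,d\mm,\qquad e_\eta''\ge\int\sigma\,d\mathbf\Gamma_2(\vartheta).$$
Lemma~\ref{lem:density} gives $\varphi_\eta'=\int\sigma Z_\vartheta$, so $\int\sigma\tr\nabla^2\vartheta=\varphi_\eta'-e_\eta'$. By \eqref{eq:han} and Jensen's inequality, $(e_\eta,\varphi_\eta)$ satisfies \eqref{eq:entropy} with $\int\sigma|\nabla\vartheta|^2$ in place of $v^2$.

Now $\varphi_\eta\to\varphi$, and a subsequence of $e_\eta$ converges to a convex function $\tilde e\ge e$ with the same endpoint values. By lower semicontinuity, $\varphi\in H^1_{\rm loc}$ and $\tilde e''\ge\mathcal F(\tilde e',\varphi')$. Apply this construction to any subinterval of an interior interval $[a,b]$. Then $e'(a+)\le\tilde e'\le e'(b-)$, so
$$\tilde e''\ge f_{ab}:=\min\{\mathcal F(x,\varphi'):e'(a+)\le x\le e'(b-)\}.$$
Thus on every subinterval, $e$ lies below the solution of $f''=f_{ab}$ with the same boundary values. Hence $e''\ge f_{ab}$ on $(a,b)$. Shrinking $[a,b]$ proves \eqref{eq:entropy}.

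Next fix $p$, an interval $[a,b]\subset(0,\infty)$, and an affine function $\lambda>0$ on it. Let $Q$ be a set of rays of positive measure on which $\log A_\theta$ is uniformly bounded near $[a,b]$. For small $\eta$, let $\mu_t$ be the normalized restriction of $d\mathfrak q_p\,dt$ to $Q\times[t,t+\eta\lambda(t)]$. This is a Wasserstein geodesic, since the transport is radial and monotone in $d(p,\cdot)$. Let $\eta\to0$. Then shrink $Q$ to a ray along refining partitions, using martingale convergence for the $L^1$-valued maps $\theta\mapsto\log A_\theta$ and $\theta\mapsto\phi\circ\gamma_\theta$. The entropies converge, up to constants, to $-\log(\lambda A_\theta)$, and $v\to1$. So on almost every ray, $\phi\in H^1_{\rm loc}$ and
$$\alpha^2-H'\ge\tfrac1m(\alpha+H+\phi')^2+\tfrac12\phi'^2+k,\qquad\alpha=\lambda'/\lambda.$$
Use countably many choices of $a,b,\lambda$, and let $\alpha$ approach $(H+\phi')/k$ at a given point. This proves \eqref{eq:riccati} almost everywhere. The singular part of $H'$ is nonpositive by log-concavity.

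Finally, for almost every pair $(p,x)$, the point $p$ is interior to a ray from $x$, and $\phi(p)$ agrees with the continuous representative on that ray. By Fubini's theorem, this gives the assertions at $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bishop}]
Evaluating \eqref{eq:Ahat} along the geodesic from $p$ to $x$ defines a symmetric function $\widehat A(p,x)$ for almost every pair with $d(p,x)\le\frac\pi2$. Thus $\mathcal K(p,x)=\kappa(d(p,x))/\widehat A(p,x)$, extended by zero, is symmetric. Monotonicity of $A_\theta/\widehat A$ and Fatou's lemma give
$$\int\mathcal K(p,x)\,d\mm(x)\le\frac1{w(p)^2}\int\lim_{t\to0}\frac{A_\theta(t)}{t^k}\,d\mathfrak q_p\le\frac1{w(p)^2}\lim_{r\to0}\frac{m\,\mm(B_r(p))}{r^m}=\frac{|\Sp^k|}{w(p)}.$$
Integrate \eqref{eq:ray} over the rays from $p$, and then over $p$. Using the symmetry of $\mathcal K$, we obtain
$$\mm(X)\int w^{2/k}d\mm\le c_k\iint\mathcal K(p,x)w(x)^q\,d\mm(p)\,d\mm(x)\le|\Sp^m|\int w^{q-1}d\mm.$$
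Since $w\le1$ and $q-1\ge2/k$, this proves $\mm(X)\le|\Sp^m|$.

If equality holds, Proposition~\ref{prop:ray} gives $w=1$ almost everywhere. Then $Z_u=0$ by Lemma~\ref{lem:density}, so $X$ is $\RCD(m-1,m)$ by \eqref{eq:han} and \cite{EKS}. At a regular point of density one, equality holds in the Bishop--Gromov inequality up to radius $\pi$. By \cite{Ket}, $X$ is a spherical suspension with this point as a pole. Its tangent cone there is $\R^m$, so $X=\Sp^m$.
\end{proof}

\section{Limits of manifolds with large scalar curvature}\label{sec:limit}

We use the standard convergence theory for Sobolev functions, heat flows and eigenfunctions under a lower Ricci bound \cite{CC,AH}.

At a regular point of a map from an $n$-manifold to an $m$-manifold, let $\sV$ be the two-dimensional kernel of the differential and $\sH=\sV^\perp$. Let $\sec(\sV)$ be the sectional curvature of $\sV$. For an orthonormal basis $e_a$ of $\sH$, put $R_\sH=\sum_{a\ne b}\sec(e_a,e_b)$. Then
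\begin{equation}\label{eq:split}
R=2\sec(\sV)+2\tr_\sH\Ric-R_\sH.
\end{equation}

Let $(M_i^n,x_i)$ be closed pointed manifolds with $\Ric\ge0$. We call maps $v_i\colon B_{L_i}(x_i)\to\R^m$, with $L_i\to\infty$, a \emph{splitting sequence} if the following hold on each ball of fixed radius:
\begin{itemize}
\item $v_i$ and $\nabla v_i$ are uniformly bounded;
\item $\Delta v_i$ and $\nabla\Delta v_i$ tend to zero uniformly;
\item the Gram matrices $\langle\nabla v_i^a,\nabla v_i^b\rangle$ tend to the identity in mean.
\end{itemize}
Along a subsequence, $M_i$ then converges to a metric measure product $\R^m\times Y$, and $v_i$ converges to the projection. Here $Y$ is a point or an $\RCD(0,2)$ space; see \cite{ABS}. Bochner's formula with a cutoff function gives
\begin{equation}\label{eq:small}
\fint_{B_L(x_i)}\sum_a\big(|\nabla^2v_i^a|^2+\Ric(\nabla v_i^a,\nabla v_i^a)\big)\longrightarrow0\qquad\text{for each }L.
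\end{equation}

\begin{lemma}\label{lem:Y}
If also $R\ge2\Lambda>0$ on $M_i$, then $Y$ is a point or an $\RCD(\Lambda,2)$ space. In particular, $Y$ is a point if $\inf_{M_i}R\to\infty$.
\end{lemma}

\begin{proof}
Let $f=P_tf_0$, where $t>0$ and $f_0$ is a compactly supported Lipschitz function on $Y$. Regard $f$ as a function on $\R^m\times Y$. Approximating $f_0$ and applying the heat flow gives functions $f_i$ on $M_i$ such that $f_i$ and $\Delta f_i$ are uniformly Lipschitz and converge locally strongly in $H^1$. Their Hessians are locally bounded in mean square. Let $\psi_i\ge0$ be uniformly Lipschitz, with uniformly bounded supports, and converge strongly in $H^1$ to $\psi$. All integrals below use normalized volume measures.

Let $\chi_i\in[0,1]$ be a fixed smooth function of the Gram matrix, supported near the identity and equal to one on a smaller neighbourhood. On its support let $W$ be the $\sV$-component of $\nabla f_i$. By \eqref{eq:split},
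$$\Ric(W,W)=\big(\tfrac12R-\tr_\sH\Ric\big)|W|^2+\tfrac12R_\sH|W|^2+\sum_a\Rm(e_a,W,W,e_a).$$
After multiplication by $\psi_i\chi_i$, the last two terms are contractions of $\Rm(\cdot,\cdot)\nabla v_i$ with tensors bounded in $H^1$. The tensor $\Rm(\cdot,\cdot)\nabla v_i$ is an antisymmetrization of $\nabla^3v_i$. So the integrals of these terms tend to zero, by integration by parts and \eqref{eq:small}. The integral of $\psi_i\chi_i\tr_\sH\Ric$ also tends to zero. Since $\Ric\ge0$, we have $\Ric(\nabla f_i,\nabla f_i)\ge(1-\eta)\Ric(W,W)-C_\eta\tr_\sH\Ric$ for each $\eta>0$. Also $\langle\nabla f_i,\nabla v_i^a\rangle\to0$ in mean. Hence
$$\liminf\int\psi_i\Ric(\nabla f_i,\nabla f_i)\ge\Lambda\int\psi|\nabla f|^2.$$
Moreover, $\nabla^2f_i(\nabla v_i^a,\nabla v_i^a)=\dv(\langle\nabla f_i,\nabla v_i^a\rangle\nabla v_i^a)+o(1)$ tends weakly to zero. Thus $\chi_i\tr_\sV\nabla^2f_i\rightharpoonup\Delta f$, and $\liminf\int\psi_i|\nabla^2f_i|^2\ge\frac12\int\psi(\Delta f)^2$.

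Pass to the limit in Bochner's formula, taking $\psi$ to be a product. We get $\Gamma_2(f)\ge\frac12(\Delta f)^2+\Lambda|\nabla f|^2$ weakly on $Y$. By density and \cite{EKS}, $Y$ is $\RCD(\Lambda,2)$. The last assertion follows from $\operatorname{diam}Y\le\pi/\sqrt\Lambda$.
\end{proof}

\begin{lemma}\label{lem:fibre}
Suppose that $\Ric\ge0$ and $R\ge2\rho_i^{-2}$ on $M_i$, where $\rho_i\to0$. Suppose that $v_i/s_i$ is a splitting sequence on $(M_i,s_i^{-2}g_i,x_i)$ whenever $\rho_i\le s_i\to0$.
\begin{enumerate}
\item If $d(x_i,x_i')\to0$ and $v_i(x_i')=O(\rho_i)$, then $d(x_i,x_i')=O(\rho_i)$.
\item Along a subsequence, $(M_i,\rho_i^{-2}g_i,x_i)$ converges to $\R^m\times Y$ with $Y$ compact. The volume measures converge to the product of Lebesgue measure with a measure of mass $4\pi\theta$, where $0\le\theta\le1$. If $\theta=1$, then $Y=\Sp^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
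If $s_i=d(x_i,x_i')\gg\rho_i$, the limit at scale $s_i$ is $\R^m$ by Lemma~\ref{lem:Y}. Then $|v_i(x_i')-v_i(x_i)|/s_i\to1$, a contradiction. This proves (1). For (2), apply Lemma~\ref{lem:Y} with $\Lambda=1$. If the sequence collapses, $\theta=0$. Otherwise volume convergence shows that the measure on $Y$ is $\mathcal H^2$. Bishop's inequality for noncollapsed $\RCD(1,2)$ spaces and its equality case \cite{DG,Ket} finish the proof.
\end{proof}

\begin{proposition}\label{prop:limit}
Let $n\ge5$ and $\rho_i\to0$. Let $N_i^n$ be closed and connected, with $\Ric\ge kg$ and $R\ge2\rho_i^{-2}$. Put $\mm_i=\vol/(4\pi\rho_i^2)$. If $\mm_i(N_i)\ge|\Sp^m|$, then $(N_i,\mm_i)$ converges to $\Sp^m$ with its volume measure.
\end{proposition}

\begin{proof}
By \eqref{eq:gromov}, $\mm_i(B_r)\le Cr^m$. So every subsequence has a limit $(X,\mm)$, which is $\RCD(k,n)$ and satisfies $\mm(B_r)\le Cr^m$ and $\mm(X)\ge|\Sp^m|$. Its essential dimension $j$ is at least $m$.

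Let $x$ be a point with tangent cone $\R^j$ and with positive finite $j$-dimensional density. Rescale $N_i$ about points converging to $x$, so slowly that the limit is $\R^j$ and the rescaled $\rho_i$ still tend to zero. Keep the same notation. Harmonic approximations $v_i$ of $m$ coordinates form a splitting sequence, so Lemma~\ref{lem:Y} gives $j=m$. We may also arrange that $|B_1|/(4\pi\rho_i^2)\to b_mw(x)$.

By the maximal inequality there are sets $G_i\subset B_1$ with $|G_i|/|B_1|\to1$ and the following property: the Gram matrices tend to the identity in mean, uniformly over all balls of radius at most one centred in $G_i$. Lemma~\ref{lem:fibre} therefore applies to $v_i-v_i(x_i)$ for any $x_i\in G_i$. Since $v_i$ converges to an isometry, it gives
$$\sup_{y\in\R^m}|G_i\cap v_i^{-1}(B_{\rho_i}(y))|\le(1+o(1))\,4\pi b_m\rho_i^n.$$
Integrating over $y\in B_{1+o(1)}(0)$ yields $|G_i|\le(1+o(1))4\pi b_m\rho_i^2$. Hence $w(x)\le1$, and Theorem~\ref{thm:bishop} applies with equality.
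\end{proof}

\section{The sharp volume estimate}\label{sec:main}

Multiply the metric in Theorem~\ref{thm:main} by $(n-1)/k$, and put $2\rho^{-2}=k(2+n\varepsilon)$. Then \eqref{eq:hyp} becomes
\begin{equation}\label{eq:norm}
\Ric\ge kg,\qquad R\ge mk+2\rho^{-2}.
\end{equation}
Since $|\Sp^n|=\frac{2\pi}{n-1}|\Sp^m|$, inequality \eqref{eq:main} becomes $|N|\le4\pi\rho^2|\Sp^m|$. The product $\Sp^m\times\Sp^2(\rho)$ satisfies \eqref{eq:norm} and has exactly this volume.

Throughout this section we consider a sequence of manifolds satisfying \eqref{eq:norm}, with $\rho\to0$ and $|N|\ge4\pi\rho^2|\Sp^m|$. It suffices to show that some member is isometric to $\Sp^m\times\Sp^2(\rho)$. We suppress the index and pass to subsequences freely. Constants are independent of the index, and $\mm=\vol/(4\pi\rho^2)$.

\subsection{The eigenfunction map}

By Proposition~\ref{prop:limit}, the first $m+1$ nonzero eigenvalues are $\lambda_a=m+\ell_a$ with $\ell_a\to0$. Choose orthogonal eigenfunctions with $\fint u_a^2=(1+\lambda_a)^{-1}$. The maps $u=(u_0,\dots,u_m)$ are uniformly Lipschitz. They converge, uniformly and strongly in $H^1$, to the standard embedding of $\Sp^m$. Put
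$$F=\frac u{|u|}\colon N\to\Sp^m,\qquad\xi=|u|^2-1,\qquad h_{ab}=\langle\nabla u_a,\nabla u_b\rangle+u_au_b-\delta_{ab}.$$
Then $\fint h=0$ and $\tau^2:=|\ell|^2+\fint|h|^2\to0$. Direct computation gives
\begin{equation}\label{eq:xi}
\tfrac12\Delta\xi=\tr h-(m+1)\xi-\sum_a\ell_au_a^2,\qquad\tfrac14|\nabla\xi|^2=h(u,u)-\xi(1+\xi).
\end{equation}
The heat flow estimate $\|\nabla\xi\|_\infty\le C(t^{-1/2}\|\xi\|_\infty+t^{1/2}\|\Delta\xi\|_\infty)$ shows that $\nabla\xi\to0$ uniformly. By \eqref{eq:xi}, $\fint|\nabla\xi|^2\le C\tau^2+C\fint\xi^2$ and $\fint\xi^2\le C\tau^2+o(1)\fint|\nabla\xi|^2$. Therefore
$$\alpha:=|h|+|\xi|+|\nabla\xi|+|\ell|\qquad\text{satisfies}\qquad\tau^2\le\fint\alpha^2\le C\tau^2.$$

Let $\sigma_1\le\dots\le\sigma_m$ be the singular values of $dF$, and let $J$ be their product. Where $J>0$, let $\Pi$ be the projection onto $\sH$, and let $\vec H$ be the mean curvature vector of the fibres. For $e\perp u(x)$ we have $d\langle F,e\rangle=d\langle u,e\rangle/|u|$ at $x$. So the $\sigma_a^2$ are the eigenvalues of the form $(I+h)/(1+\xi)$ on $u^\perp$. With \eqref{eq:xi}, this gives
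\begin{equation}\label{eq:J}
J=1+\tfrac12\tr h-\tfrac{m+1}2\xi+O(\alpha^2).
\end{equation}
Let $\chi\in[0,1]$ be a fixed smooth function of $h$, equal to one for $|h|\le\frac14$ and to zero for $|h|\ge\frac12$. Define $E=\Ric-kg\ge0$ and
$$B_a=\nabla^2u_a+u_a\chi\Pi,\qquad\cE=|B|^2+\sum_aE(\nabla u_a,\nabla u_a)+\alpha^2,\qquad\delta=\fint\cE.$$
On $\{|h|\ge\frac14\}$ we have $1\le C\alpha^2\le C\cE$, which absorbs the errors caused by the cutoff. Note that $\sum_ae_a\nabla^2u_a=\sum_ae_aB_a$ at $x$ if $e\perp u(x)$, and that $du=F\,d|u|$ on $\sV$. It follows that
\begin{equation}\label{eq:grad}
|\nabla h|+|\nabla J|+\sigma_1|\nabla\Pi|\le C\sqrt\cE,\qquad(1-\chi)+|\nabla\chi|\le C\cE.
\end{equation}

Put $Z_a=-\chi\tr_\sV\nabla^2u_a=-\chi\tr_\sV B_a$. Where $\chi=1$, we have $\langle B_a,\Pi\rangle=Z_a-\ell_au_a$. Bochner's formula therefore gives
\begin{equation}\label{eq:bochner}
\begin{split}
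\tfrac12\Delta h_{ab}={}&\langle B_a,B_b\rangle+E(\nabla u_a,\nabla u_b)-u_aZ_b-u_bZ_a\\
&+\tfrac12(\ell_a+\ell_b)(2u_au_b-\delta_{ab})+O(\alpha\sqrt\cE).
\end{split}
\end{equation}
Writing $u=|u|F$, we also have, for each fixed smooth function $f$ on $\Sp^m$,
\begin{equation}\label{eq:Z}
Z=\chi|u|\,dF(\vec H)-\chi F\tr_\sV\nabla^2|u|,\qquad\fint f(F)\chi\tr_\sV\nabla^2|u|=O(\tau\sqrt\delta).
\end{equation}
The second relation follows by integration by parts and \eqref{eq:grad}, since $\nabla(f\circ F)$ lies in $\sH$.

Let $\nu$ be the push-forward of $J\mm$ under $F$.

\begin{lemma}\label{lem:lower}
We have $\delta\to0$ and $\nu(\Sp^m)\ge|\Sp^m|+c\delta-C\tau^2$ for some $c>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:Z}, $\fint\langle u,Z\rangle=O(\tau\sqrt\delta)$. Integrating the trace of \eqref{eq:bochner} gives
$$\frac{m-1}{m+1}\sum_a\ell_a=\delta+O(\tau\sqrt\delta).$$
In particular $\delta\to0$. Since $\fint\xi=-(m+1)^{-2}\sum_a\ell_a+O(\tau^2)$, equation \eqref{eq:J} gives
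$$\fint J=1+\frac{\delta}{2(m-1)}+O(\tau\sqrt\delta).$$
Now use $\mm(N)\ge|\Sp^m|$.
\end{proof}

\subsection{The Gauss--Bonnet theorem on the fibres}

\begin{lemma}\label{lem:GB}
Let $\zeta\ge0$ be smooth on $\Sp^m$. Suppose that every regular fibre of $F$ over $\{\zeta>0\}$ has at most one component. With $\psi=\zeta\circ F$,
$$\int\zeta\,d\nu\le\int_{\Sp^m}\zeta+C\rho^2\int_N\big(\psi\cE+|\nabla\psi|\sqrt\cE\big)d\mm.$$
\end{lemma}

\begin{proof}
Let $K$ be the Gauss curvature of the fibres. By \eqref{eq:split} and the Gauss equation,
\begin{equation}\label{eq:gauss}
R-2K=2\tr_\sH\Ric-R_\sH+O(|\nabla\Pi|^2)\qquad\text{on }\{J>0\}.
\end{equation}
We will show that $JK$ is integrable and that
\begin{equation}\label{eq:goal}
\int\psi J(R-mk-2K)\,d\vol\le C\int\big(\psi\cE+|\nabla\psi|\sqrt\cE\big)d\vol.
\end{equation}
The coarea formula, Sard's theorem and the Gauss--Bonnet theorem give $\int\psi JK\le4\pi\int\zeta$. So \eqref{eq:goal} and \eqref{eq:norm} imply the lemma.

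Split $\psi=\psi\chi+\psi(1-\chi)$. On $\supp\chi$ we have $\tr_\sH\Ric=mk+O(\cE)$. The difference $\tr_\sH\Ric-R_\sH$ is the mixed scalar curvature of $\sH$ and $\sV$. By Walczak's formula \cite{Wal}, it equals $\dv W+O(|\nabla\Pi|^2)$, where $W=O(|\nabla\Pi|)$ is the sum of the mean curvature vectors of the two distributions. Integration by parts and \eqref{eq:grad} bound the contribution of $\psi\chi$ as required.

On the support of $1-\chi$ we have $1+|\nabla^2u|+|\nabla^2F|\le C\sqrt\cE$, where $F$ is regarded as $\R^{m+1}$-valued. It is therefore enough to prove, for smooth $\psi_1\ge0$, that
\begin{equation}\label{eq:deg}
\int\psi_1J\big(\tr_\sH\Ric+|\nabla\Pi|^2\big)+\left|\int\psi_1JR_\sH\right|\le C\int\big(\psi_1P^2+|\nabla\psi_1|P\big),
\end{equation}
where $P=1+|\nabla^2u|$. This also shows that $JK$ is integrable.

Let $\omega=F^*\vol_{\Sp^m}$, so that $|\omega|=J$. The rough Laplacian of $du_a$ is $\Ric(du_a)-\lambda_adu_a$. Hence that of $\omega$ is $\Ric\cdot\,\omega+O(P^2)$, where $\Ric$ acts as a derivation. Moreover $\langle\Ric\cdot\,\omega,\omega\rangle=J^2\tr_\sH\Ric$ and $|\nabla(\omega/J)|^2=\frac12|\nabla\Pi|^2$. Regularizing $J$ by $(J^2+\eta)^{1/2}$ gives, in distributions,
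$$\Delta J\ge J\big(\tr_\sH\Ric+\tfrac12|\nabla\Pi|^2\big)-CP^2.$$
Since $|\nabla J|\le CP$, this bounds the first integral in \eqref{eq:deg}.

For the second, consider on $\{J>0\}$ the surjective bundle map
$$M\colon F^*T\Sp^m\otimes\sH\to\Lambda^2\sH,\qquad M(e\otimes X)=\nabla\langle F,e\rangle\wedge X.$$
The eigenvalues of $MM^*$ are $\sigma_a^2+\sigma_b^2$ with $a<b$. So the right inverse $M^+=M^*(MM^*)^{-1}$ has norm at most $C\sigma_2^{-1}$. Its derivative with respect to the induced connections is
$$-M^+(\nabla M)M^++(1-M^+M)(\nabla M)^*(MM^*)^{-1}=O(P\sigma_2^{-2}).$$
The second fundamental forms of $\sH\subset TN$ and $F^*T\Sp^m\subset\R^{m+1}$ are $O(P\sigma_1^{-1})$, and so is $\nabla\log J$. Extend $\Theta=JM^+$ by zero on the orthogonal complement of $\Lambda^2\sH$, and regard it as an $\R^{m+1}$-valued tensor on $N$. Then
$$|\Theta|\le C\sigma_1,\qquad|\nabla\Theta|\le\frac{CPJ}{\sigma_1\sigma_2}\le CP.$$
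Thus $\Theta$, set equal to zero on $\{J=0\}$, is Lipschitz. If $\mathcal R$ is the curvature operator, then $JR_\sH=2\tr_{\Lambda^2\sH}(\mathcal RM\Theta)$. This is a contraction of $\Theta$ with $\Rm(\cdot,\cdot)\nabla F$, and hence with $\nabla^3F$. One integration by parts completes the proof of \eqref{eq:deg}.
\end{proof}

We next locate the connected fibres. Assume $\delta>0$, and put
$$G=\Big\{x\in N:\ \fint_{B_s(x)}|h|^2\le\delta^{1/n}\text{ for all }s>0\Big\}.$$
By \eqref{eq:grad} and the Sobolev inequality, $\fint|h|^{2n/(n-2)}\le C\delta^{n/(n-2)}$. The maximal inequality gives
\begin{equation}\label{eq:G}
\mm(N\setminus G)\le C\delta^{\frac{n-1}{n-2}}=o(\delta).
\end{equation}
Take a smooth partition of unity $\{\zeta_j\}$ on $\Sp^m$ subordinate to the $2\rho$-balls about a maximal $\rho$-separated set, with $|\nabla\zeta_j|\le C/\rho$ and $\int\zeta_j\ge\rho^m/C$.

\begin{lemma}\label{lem:conn}
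There is $c_0>0$ such that the following holds far enough along the sequence. If $\supp\zeta_j$ meets $F(G)$, then $F^{-1}(\supp\zeta_j)$ has diameter at most $C\rho$. If in addition $\int\zeta_j\,d\nu\ge(1-c_0)\int\zeta_j$, then every fibre over $\supp\zeta_j$ is connected.
\end{lemma}

\begin{proof}
Consider any sequence of indices $j$, points $x\in G$ with $F(x)\in\supp\zeta_j$, and points $y\in\supp\zeta_j$. Let $v$ be the orthogonal projection of $u$ to $y^\perp\cong\R^m$. Its Gram matrix is $I+h|_{y^\perp}-v\otimes v$, and $v(x)=O(\rho)$. So Lemma~\ref{lem:fibre} applies at $x$. Since $F$ converges to an isometry, part (1) gives the diameter bound.

At scale $\rho$ we have $J\to1$ in mean, and $F=(1+o(1))v$ in normal coordinates at $y$. Hence $\int\zeta_j\,d\nu/\int\zeta_j\to\theta$, with $\theta$ as in part (2). If no $c_0$ exists, we may therefore choose the sequence so that $\theta=1$ and $F^{-1}(y)$ is not connected. Rescale by $\rho^{-1}$. The limit is $\R^m\times\Sp^2$. On large balls, $F^{-1}(y)$ is the zero set of $v$, and it lies in shrinking neighbourhoods of $\{0\}\times\Sp^2$.

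We use the canonical Reifenberg theorem \cite[Theorem~7.10]{CJN}. It states that, on a ball with almost nonnegative Ricci curvature that is sufficiently close to a Euclidean ball of the same dimension, a harmonic almost splitting map of full rank is a homeomorphism from a smaller ball onto its image. Before rescaling, extend each $u_a$ to the harmonic function $\cosh(\sqrt{\lambda_a}\,t)u_a$ on $N\times\R$. This gives a harmonic extension $\tilde v$ of $v$. After rescaling, $(\tilde v,t)$ converges to the projection $\R^{m+1}\times\Sp^2\to\R^{m+1}$.

Fix a small $s>0$. On a ball of radius $10s$ approximating a ball centred on $\{0\}\times\Sp^2$, complete $(\tilde v,t)$ by two harmonic functions to an almost splitting map of full rank. By the theorem just quoted and invariance of domain, this is a chart close to the Euclidean coordinates. In it, $F^{-1}(y)\times\{0\}$ is a coordinate two-plane. So the fibre meets the concentric ball of radius $s/10$, and all its points in the ball of radius $s$ lie in one component. Apply this at the points of an $s/10$-net of the connected space $\Sp^2$. It follows that $F^{-1}(y)$ is connected, a contradiction.
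\end{proof}

\begin{proposition}\label{prop:area}
If $\delta>0$ along the sequence, then $\delta\le C\tau^2$, and
$$\int f\,d\nu=\int_{\Sp^m}f+o(\tau)\qquad\text{for each }f\in C^\infty(\Sp^m).$$
\end{proposition}

\begin{proof}
Call $j$ good if it satisfies both conditions in Lemma~\ref{lem:conn}. Let $\zeta$ be the sum of the good $\zeta_j$, and let $\beta=\int_{\Sp^m}(1-\zeta)$. By \eqref{eq:G},
\begin{equation}\label{eq:bad}
\int(1-\zeta)\,d\nu\le(1-c_0)\beta+o(\delta).
\end{equation}
The set $\{\nabla\zeta\ne0\}$ is covered by the good supports that meet a support which is not good. There are at most $C\beta\rho^{-m}$ of them. The preimage of each has $\mm$-measure at most $C\rho^m$, by Lemma~\ref{lem:conn}. So Lemma~\ref{lem:GB} and the Cauchy--Schwarz inequality give, for a fixed smooth $f\ge0$,
\begin{equation}\label{eq:good}
\int f\zeta\,d\nu\le\int_{\Sp^m}f\zeta+C\|f\|_\infty\big(\rho^2\delta+\rho\sqrt{\beta\delta}\big)+C\|\nabla f\|_\infty\rho^2\sqrt\delta.
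\end{equation}
Take $f=1$ and add \eqref{eq:bad}. We get $\nu(\Sp^m)\le|\Sp^m|-\frac12c_0\beta+o(\delta)$. Lemma~\ref{lem:lower} now gives $\delta+\beta\le C\tau^2$ and $\nu(\Sp^m)=|\Sp^m|+O(\tau^2)$.

Consequently \eqref{eq:bad} and \eqref{eq:good} give $\int f\,d\nu\le\int f+o(\tau)$ for $f\ge0$. For general $f$, apply this to $\|f\|_\infty\pm f$.
\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $\delta>0$ along the sequence. Then $\tau>0$ and $\delta\le C\tau^2$. Let $X$ be a smooth vector field on $\Sp^m$, with lift $\widetilde X$ to $\sH$. The first variation of the area of the fibres gives
$$\dv(J\widetilde X)=J\big((\dv X)\circ F-\langle\vec H,\widetilde X\rangle\big).$$
Multiply by $\chi$ and integrate. By \eqref{eq:grad} and Proposition~\ref{prop:area},
$$\int\chi J\langle\vec H,\widetilde X\rangle\,d\mm=\int\dv X\,d\nu+O(\delta)=o(\tau).$$
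On $\supp\chi$ we have $J\langle\vec H,\widetilde X\rangle=|u|\langle dF(\vec H),X\rangle+O(\cE)$. Take $X=f\nabla y_a$, where $y_a$ is a coordinate function on $\Sp^m$. By \eqref{eq:Z}, $\fint f(F)Z_a=o(\tau)$ for each smooth $f$. Since $u=F+O(\alpha)$, equation \eqref{eq:bochner} now gives
\begin{equation}\label{eq:final}
-\fint\langle\nabla(f\circ F),\nabla h_{ab}\rangle=(\ell_a+\ell_b)\fint f(F)(2u_au_b-\delta_{ab})+o(\tau).
\end{equation}
Taking $f=1$ and $a=b$ shows that $\ell=o(\tau)$. Hence $\fint|h/\tau|^2\to1$.

By \eqref{eq:grad}, $h/\tau$ is bounded in $H^1$. A subsequence converges strongly in $L^2$ and weakly in $H^1$ to a matrix-valued function $\dot h$ on $\Sp^m$, with $\fint\dot h=0$ and $\fint|\dot h|^2=1$. Since $f\circ F\to f$ strongly in $H^1$, equation \eqref{eq:final} shows that $\dot h$ is harmonic. It is therefore constant, which is a contradiction.

Thus $\delta=0$ for some member of the sequence. For this member $h=0$, $\xi=0$ and $\nabla\Pi=0$. So $F$ is a Riemannian submersion with parallel horizontal distribution. Since $\Sp^m$ is simply connected, $N$ is isometric to $\Sp^m\times\Sigma$ for a closed connected surface $\Sigma$. By \eqref{eq:norm}, $K_\Sigma\ge\rho^{-2}$, while the volume assumption gives $|\Sigma|\ge4\pi\rho^2$. The Gauss--Bonnet theorem forces $\Sigma=\Sp^2(\rho)$.
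\end{proof}

\end{document}
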